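\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Instability of expanding elliptical drops]
{Instability of expanding elliptical drops and loss of the Taylor sign condition}
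\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It has been known since Dirichlet that a body of ideal fluid can deform while remaining an ellipsoid. For a drop in vacuum without surface tension, these affine motions are the basic examples of global solutions of the free-boundary Euler equations. Their expanding counterparts for a compressible gas are globally stable in Sobolev spaces. We show that for an incompressible fluid in the plane the opposite is true. Every affine motion that satisfies the Taylor sign condition has perturbations, arbitrarily small in $C^\infty$, that violate this condition in finite time, and so leave the class in which the problem is known to be well posed. This includes Dirichlet's irrotational ellipse. The perturbed flows have constant vorticity. The cause is a buckling of the thin sheared layer into which the drop stretches, which amplifies the $n$-th boundary mode by a factor $e^{c\sqrt n}$.
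\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Dirichlet \cite{Dirichlet} discovered that the equations of an ideal fluid with a free surface have solutions whose flow map is linear at each time. We study the stability of such motions for a planar drop surrounded by vacuum. The drop occupies a bounded domain $\Omega_t\subset\R^2$ that moves with the fluid, and its velocity $u$ and pressure $p$ satisfy
\begin{equation}\label{e:euler}
\D_tu+u\cdot\nabla u+\nabla p=0,\quad \nabla\cdot u=0\quad\text{in }\Omega_t,
\qquad p=0\quad\text{on }\D\Omega_t .
\end{equation}
The initial-value problem is locally well posed in Sobolev spaces \cite{Lindblad,CS,IPTT} under the \emph{Taylor sign condition}
\begin{equation}\label{e:taylor}
a:=-\nu\cdot\nabla p>0\quad\text{on }\D\Omega_t,
\end{equation}
where $\nu$ is the outward unit normal. Without this condition it can be ill posed \cite{Ebin}.

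Let $B$ be the unit disk. An \emph{affine motion} is a solution of \eqref{e:euler} whose domain, velocity and pressure are
\begin{equation}\label{e:affine}
A(t)B,\qquad U(z,t)=\dot AA^{-1}z,\qquad p_A(z,t)=\tfrac12\lambda(t)\bigl(1-|A^{-1}z|^2\bigr),
\end{equation}
where $A$ is a geodesic in $\mathrm{SL}(2,\R)$ for the Euclidean metric:
\begin{equation}\label{e:geo}
\ddot A=\lambda A^{-\top},\qquad \det A=1 .
\end{equation}
Roberts, Shkoller and Sideris \cite{RSS} classified these motions. They exist for all time, $\lambda$ never changes sign, and \eqref{e:taylor} holds exactly when $\lambda>0$. In that case the drop stretches into an ellipse with length of order $t$ and thickness of order $1/t$.

For a compressible gas, Had\v zi\'c and Jang \cite{HJ} and Shkoller and Sideris \cite{SS} proved that expanding affine motions are globally stable: small perturbations in Sobolev spaces give global solutions. It is natural to ask whether expansion has the same effect on an incompressible drop. \emph{Do all smooth data near an affine motion with $\lambda>0$ produce global solutions that satisfy \eqref{e:taylor}?} As far as we know, this has not been decided for any planar affine motion. We show that the answer is negative for all of them.

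The mechanism is the following. As the drop thins, its pressure decays like $t^{-4}$. Its vorticity does not decay, and it takes the form of a shear across the thin direction. A sheared layer between two free surfaces is unstable at wavelengths longer than a fixed multiple of its thickness. The $n$-th boundary mode has wavelength about $t/n$, so it becomes unstable at a time of order $\sqrt n$, and then grows at a rate of order one for a comparable time. The resulting factor $e^{c\sqrt n}$ overcomes smallness in every Sobolev norm. By then the background pressure is so weak that the sign of $a$ is reversed while the perturbation is still in the linear regime.

\subsection{Main results}
We say that initial data $(\Omega_0^j,u_0^j)$ \emph{converge in $C^\infty$} to those of an affine motion $A$ if there are diffeomorphisms $\Xi_j\colon\overline B\to\overline{\Omega^j_0}$ such that $\Xi_j\to A(0)$ and $u_0^j\circ\Xi_j\to\dot A(0)$ in $C^k(\overline B)$ for every $k$.

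\smallskip
\textit{Failure of global stability.} Our principal result is this.

\begin{theorem}\label{t:main}
Let $A$ be any planar affine motion with $\lambda>0$. Then there are smooth solutions $(\Omega^j_t,u^j)$ of \eqref{e:euler} on intervals $[0,T_j]$, each with constant vorticity, such that
\begin{itemize}
\item[(i)] their initial data satisfy \eqref{e:taylor} and converge in $C^\infty$ to those of $A$, and
\item[(ii)] for each $j$, the coefficient $a$ is strictly negative at some boundary point at some time in $(0,T_j]$.
\end{itemize}
\end{theorem}

If $A$ is irrotational, the vorticity of $u^j$ tends to zero. It cannot be taken equal to zero. Indeed, a nonuniform irrotational flow has superharmonic pressure, and \eqref{e:taylor} then follows from Hopf's lemma.

For $s>2$, let $\mathbf H^s$ be the state space of Ifrim, Pineau, Tataru and Taylor \cite{IPTT}. It consists of bounded connected domains with $H^s$ boundary, carrying divergence-free $H^s$ velocity fields for which $\inf a>0$. They prove that each state in $\mathbf H^s$ is the initial value of a unique local solution that is continuous in time with values in $\mathbf H^s$.

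\begin{corollary}\label{c:life}
For every $s>2$, the maximal solution in $\mathbf H^s$ with any of the initial data in Theorem~\ref{t:main} has finite lifespan.
\end{corollary}

\textit{Size of the perturbation.} We call an affine motion \emph{generic} if $\lambda>0$, its vorticity is not zero, and $A(t)B$ is never a disk. Theorem~\ref{t:main} follows from a more precise statement about such motions.

\begin{theorem}\label{t:quant}
Let $A$ be a generic affine motion. There is $C>0$ such that for every large $T$ there is a smooth solution of \eqref{e:euler} on $[0,T]$ of the form
\[
\D\Omega_t=\bigl\{\sqrt{1+2f}\;A(t)e^{i\vartheta}:\vartheta\in\R\bigr\},\qquad u=U+\nabla\Phi,
\]
where $f$ depends on $\vartheta$ and $t$, with the following properties.
\begin{itemize}
\item[(a)] At $t=0$, both $f$ and the boundary value of $\Phi$ are linear combinations of $\cos n\vartheta$ and $\sin n\vartheta$ with coefficients at most $Ce^{-\sqrt n/C}$ in size, where $T^2/C\le n\le CT^2$.
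\item[(b)] For $0\le t\le T$ we have $|f|\le CT^{-5}$ and $|\nabla\Phi|\le CT^{-4}$.
\item[(c)] At some time in $[T-C,T]$ we have $a<0$ at a point of $\D\Omega_t$.
\end{itemize}
\end{theorem}

By (a), the initial boundary perturbations tend to zero even in every Gevrey class of index greater than $2$.

The breakdown in these theorems is the loss of \eqref{e:taylor}. The particular solutions we construct have analytic boundaries and stay smooth up to time $T$. We do not address perturbations that are small in Gevrey classes of index at most $2$, or drops in three dimensions.

\subsection{Related work on affine motions and the sign condition}
Affine motions of a free drop were studied by Ovsyannikov \cite{Ovs} and by Sideris \cite{Sideris}; see \cite{LP} for more of their history. Linearized perturbations of a deforming ellipse were considered by Pukhnachev \cite{Pukh}, and linearized vortical perturbations of unsteady free-boundary flows by Andreev \cite{Andreev}.

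The closest earlier result is due to Sideris \cite{Sideris}. In three dimensions he found that axisymmetric irrotational affine motions have positive pressure for all time, while generic swirling ones violate \eqref{e:taylor} on a bounded time interval. That effect takes place within the affine family. It has no planar counterpart, since in the plane the sign of $\lambda$ is conserved.

Finite-time loss of the corresponding sign condition for the Muskat problem was proved by Castro, C\'ordoba, Fefferman, Gancedo and L\'opez-Fern\'andez \cite{CCFGL}. For water waves it was proved by Su \cite{Su}, who sends a strong pair of point vortices toward the surface. In Theorem~\ref{t:main}, by contrast, the vorticity is constant and may be arbitrarily weak, and the data are arbitrarily close to those of a global solution that satisfies \eqref{e:taylor}.

Several ingredients of our proof are adapted from elsewhere. Boundary formulations for constant vorticity are standard \cite{Wahlen}. The separation of modes in elliptic coordinates goes back to Love's analysis of Kirchhoff's vortex \cite{Love}. The instability of a sheared layer between two free edges is familiar from the theory of accretion tori \cite{GGN}. We pass from linear to nonlinear growth by comparing twice the growth rate of one mode with the largest growth rate, in the spirit of Guo and Strauss \cite{GS} and Grenier \cite{Grenier}. Our Fourier norms are of the type used by Duchon and Robert \cite{DR}, with a shrinking radius of analyticity as in the Cauchy--Kovalevskaya approach to water waves \cite{KN}. Two features need additional work here. The background is not steady, so many other modes grow while the chosen one is still dormant. Also, the nonlinear estimates must be uniform as the ellipse degenerates to a segment.

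\subsection{Plan}
Section~\ref{s:prelim} describes affine motions in elliptic coordinates. In section~\ref{s:bdry} we reduce the problem to the boundary and derive a formula for $a$. Section~\ref{s:linear} treats the linearized equations. The nonlinear solutions are constructed in section~\ref{s:nonlinear}, and the theorems are proved in section~\ref{s:sign}. An appendix contains elementary bounds for the growth rate.

\section{Preliminaries: affine motions in elliptic coordinates}\label{s:prelim}

We identify $\R^2$ with $\C$, write $z^\perp=iz$, and use a dot for the Euclidean inner product. Write $A\xi=\alpha\xi+\beta\bar\xi$. Then $A^{-\top}\xi=\alpha\xi-\beta\bar\xi$, and \eqref{e:geo} reads
\[
\ddot\alpha=\lambda\alpha,\qquad \ddot\beta=-\lambda\beta,\qquad |\alpha|^2-|\beta|^2=1 .
\]
Put $S=|\alpha|^2+|\beta|^2$. Differentiating the constraint twice gives $\lambda S=|\dot\beta|^2-|\dot\alpha|^2$, whence $\frac{d}{dt}(\lambda S)=-\lambda\dot S$. The quantities
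\[
\lambda S^2,\qquad e_0=|\dot\alpha|^2+|\dot\beta|^2,\qquad j_\alpha=\im(\bar\alpha\dot\alpha),\qquad j_\beta=\im(\bar\beta\dot\beta)
\]
are therefore constant. The vorticity of $U$ is $\omega=2(j_\alpha-j_\beta)$, and $A(t)B$ is a disk exactly when $\beta(t)=0$.

\begin{lemma}\label{l:dense}
The initial data of generic affine motions are dense among those of affine motions with $\lambda>0$.
\end{lemma}
\begin{proof}
The condition $\lambda>0$ is open. The function $j_\beta(j_\alpha-j_\beta)$ is real analytic and not identically zero on the tangent bundle of $\mathrm{SL}(2,\R)$, which is connected. So it is nonzero on a dense set. There $\omega\ne0$ and $\beta$ never vanishes.
\end{proof}

Until the end of the proof of Theorem~\ref{t:quant} we fix a generic motion. After a reflection and a rescaling of time we may assume that $\omega=1$. Constants $C$ may depend on this motion, but never on $T$ or on a mode number. Choose continuous arguments for $\alpha$ and $\beta$, and define
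\[
e^{2\mu}=\frac{|\alpha|}{|\beta|},\qquad c=2\sqrt{|\alpha\beta|}\,e^{\frac i2(\arg\alpha+\arg\beta)},\qquad \theta=\vartheta+\tfrac12(\arg\alpha-\arg\beta).
\]
Then $\mu>0$ and
\begin{equation}\label{e:ell}
A(t)e^{i\vartheta}=c\cosh(\mu+i\theta),\qquad |c|^2=\frac2{\sinh2\mu},\qquad S=\coth2\mu .
\end{equation}
We use $\theta$ as the boundary coordinate. The time derivative at fixed $\vartheta$ is
\begin{equation}\label{e:Dt}
D_t=\D_t+\varpi\,\D_\theta,\qquad
\varpi=\frac{j_\alpha}{2|\alpha|^2}-\frac{j_\beta}{2|\beta|^2}
=\frac{j_\alpha}2(1-e^{-4\mu})-\frac{j_\beta}2(e^{4\mu}-1).
\end{equation}

\begin{lemma}\label{l:asymp}
We have $2e_0t^2\mu(t)\to1$ as $t\to\infty$, and $\dot\mu<0$ on some interval $[t_0,\infty)$. For all $t\ge0$,
\[
0<\lambda\le C\mu^2,\qquad |\varpi-\mu|\le C\mu^2,\qquad
\Bigl|\frac{\dot\mu}\mu\Bigr|+\Bigl|\frac{\dot\lambda}\lambda\Bigr|\le\frac C{1+t}.
\]
\end{lemma}
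\begin{proof}
We have $\ddot S=2e_0+2\lambda$ with $e_0>0$. So $S$ grows at least quadratically, and $\lambda$, a constant multiple of $S^{-2}$, is integrable. Hence $\dot S=2e_0t+O(1)$ and $S=e_0t^2+O(1+t)$. The claims follow from $S=\coth2\mu$ and \eqref{e:Dt}, since $2(j_\alpha-j_\beta)=1$.
\end{proof}

\section{Perturbations with constant vorticity}\label{s:bdry}

\subsection{Equations on the boundary}
Let $f(\theta,t)$ and $\phi(\theta,t)$ be smooth, real and $2\pi$-periodic in $\theta$, with $1+2f>0$. Let $\Omega_t$ be the star-shaped domain bounded by the curve
\begin{equation}\label{e:curve}
z=\varrho\,c\cosh(\mu+i\theta),\qquad \varrho=\sqrt{1+2f}.
\end{equation}
Let $H=\Phi+i\Psi$ be the holomorphic function in $\Omega_t$ with $\Phi=\phi$ on the boundary and $\Psi(0)=0$. We write $\psi$ for the boundary value of $\Psi$, and
\[
Z=zH_z=z\cdot\nabla\Phi+i\,z\cdot\nabla\Psi .
\]
The system we shall solve is
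\begin{equation}\label{e:sys}
\boxed{\ D_tf=\psi_\theta,\qquad
D_t\phi+\psi+\lambda f=\varrho^{-2}\psi_\theta\re Z-\tfrac12|H_z|^2,\ }
\end{equation}
where the second equation is required only up to a function of $t$ alone.

\begin{proposition}\label{p:red}
If $(f,\phi)$ is a smooth solution of \eqref{e:sys}, then $\Omega_t$ and $u=U+\nabla\Phi$ form a smooth solution of \eqref{e:euler} with vorticity $1$.
\end{proposition}
\begin{proof}
The coordinates $\ell=\frac12(|A^{-1}z|^2-1)$ and $\vartheta=\arg A^{-1}z$ are transported by $U$. In them the area element is $d\ell\,d\vartheta$ and the boundary is the graph $\ell=f$. Thus $D_tf\,d\vartheta$ is the rate at which a boundary element sweeps out area relative to the flow of $U$. The flux of $\nabla\Phi$ across that element is $d\psi$. So the first equation says that the boundary moves with $u$.

For fields of vorticity $1$ we have $u\cdot\nabla u=\frac12\nabla|u|^2+u^\perp$. Since $(\nabla\Phi)^\perp=\nabla\Psi$, the momentum equation holds with
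\[
p=p_A-(\D_t+U\cdot\nabla)\Phi-\Psi-\tfrac12|\nabla\Phi|^2+p_0(t)
\]
for any function $p_0$. On the boundary $p_A=-\lambda f$, and
\[
(\D_t+U\cdot\nabla)\Phi=D_t\phi-(D_tf)\,\D_\ell\Phi,\qquad \D_\ell\Phi=\varrho^{-2}\re Z .
\]
By the second equation, we can choose $p_0$ so that $p=0$ there.
\end{proof}

\subsection{A formula for the Taylor coefficient}

\begin{lemma}\label{l:a}
Along the path $z(t)$ of a fluid particle on the boundary,
\begin{equation}\label{e:a}
(\nu\cdot z)\,a=\lambda\varrho^2+\frac d{dt}\re Z+\im Z-|H_z|^2,
\qquad \dot\theta=\varpi-\varrho^{-2}\im Z .
\end{equation}
\end{lemma}
\begin{proof}
Let $M=\dot AA^{-1}$, so that $\dot M+M^2=\lambda A^{-\top}A^{-1}$ and $(M-M^\top)z=z^\perp$. From $\dot z=Mz+\nabla\Phi$ and $\ddot z=-\nabla p=a\nu$ we get
\[
\frac d{dt}\nabla\Phi=a\nu-\lambda A^{-\top}A^{-1}z-M\nabla\Phi .
\]
Therefore
\[
\frac d{dt}(z\cdot\nabla\Phi)=z^\perp\cdot\nabla\Phi+|\nabla\Phi|^2+(\nu\cdot z)a-\lambda\varrho^2 .
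\]
Since $z^\perp\cdot\nabla\Phi=-\im Z$, this is the first formula. Next, $\xi=A^{-1}z$ satisfies $\dot\xi=A^{-1}\nabla\Phi$. As $\det A=1$, it follows that $\varrho^2\dot\vartheta=\xi^\perp\cdot\dot\xi=z^\perp\cdot\nabla\Phi$, which gives the second.
\end{proof}

Note that $\nu\cdot z>0$ on the curve \eqref{e:curve}.

\section{The linearized flow}\label{s:linear}

\subsection{Equations for one mode}
The functions $\cosh m\zeta$ are polynomials in $z=c\cosh\zeta$. Taking real and imaginary parts at $\zeta=\mu+i\theta$, we see that when $f=0$ we have $\psi=\cH\phi$ up to a constant, where
\[
\cH\cos m\theta=\tanh(m\mu)\sin m\theta,\qquad \cH\sin m\theta=-\coth(m\mu)\cos m\theta .
\]
So the linearization of \eqref{e:sys} is
\begin{equation}\label{e:lin}
D_tf=\D_\theta\cH\phi,\qquad D_t\phi+\cH\phi+\lambda f=0 .
\end{equation}
For $m\ge1$ put $K=m\mu(t)$ and $\sigma=\coth K$, and substitute
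\begin{equation}\label{e:mode}
f=\mu^2(d_1\cos m\theta+d_2\sin m\theta),\qquad
\phi=\mu^3(\sigma v_1\cos m\theta+v_2\sin m\theta).
\end{equation}
Then \eqref{e:lin} becomes the following system for $X=(d,v)\in\R^2\times\R^2$:
\begin{equation}\label{e:ode}
\begin{aligned}
\dot d&=m\varpi\,d^\perp+K(v_1,\sigma v_2)-2\frac{\dot\mu}\mu\,d,\\
\dot v_1&=\Bigl(1-\frac{m\varpi}\sigma\Bigr)v_2-\frac\lambda{\mu\sigma}\,d_1-\Bigl(3\frac{\dot\mu}\mu+\frac{\dot\sigma}\sigma\Bigr)v_1,\\
\dot v_2&=(m\varpi\sigma-1)v_1-\frac\lambda\mu\,d_2-3\frac{\dot\mu}\mu\,v_2 .
\end{aligned}
\end{equation}
Here $|\dot\sigma/\sigma|\le|\dot\mu/\mu|$. Define
\begin{equation}\label{e:PQ}
P(K)=1-K\tanh K,\qquad Q(K)=K\coth K-1,\qquad \gamma(K)=\sqrt{\max(PQ,0)} .
\end{equation}
The function $Q$ is positive and increasing. The function $P$ is decreasing, with a single zero $K_*>1$. Moreover
\begin{equation}\label{e:P+Q}
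0<P+Q=\frac{2K}{\sinh2K}<1 .
\end{equation}
By Lemma~\ref{l:asymp}, as long as $K\le K_1$ we have, with constants depending on $K_1$,
\begin{equation}\label{e:slow}
|\dot v_1-Pv_2|+|\dot v_2-Qv_1|\le\frac{C|X|}{1+t},\qquad
\Bigl|\frac{d}{dt}|d|\Bigr|\le C|v|+\frac{C|d|}{1+t}.
\end{equation}
Thus $\gamma$ is the instantaneous growth rate. We set
\[
\Gamma_m(s,t)=\int_s^t\gamma(m\mu(t'))\,dt' .
\]

\subsection{An upper bound for all modes}

\begin{proposition}\label{p:upper}
For each $\delta>0$ there is $C_\delta$ such that for all $m\ge1$ and all $s,t\ge0$, in either order, every solution of \eqref{e:ode} satisfies
\[
|X(t)|\le C_\delta\Bigl(1+m\Bigl|\int_s^t\mu\Bigr|\Bigr)\,e^{|\Gamma_m(s,t)|+\delta|t-s|}\,|X(s)| .
\]
\end{proposition}
\begin{proof}
Let $0<\delta<1$. It suffices to prove the bound with $C\sqrt\delta$ in place of $\delta$ in the exponent. Terms of size $C_\delta/(1+t)$ in a growth rate are harmless, since their integral between $s$ and $t$ is at most $\delta|t-s|+C_\delta'$.

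Since $|m\varpi|\le CK$, we can fix $K_1\ge2$ so that $|m\varpi|\le\delta\sinh2K$ whenever $K\ge K_1$. Let $t_m$ be the first time $t\ge t_0$ at which $K\le K_1$. It is enough to treat the two sides of $t_m$ separately, provided the prefactor $1+m|\int\mu|$ is needed on only one of them.

On $[0,t_m]$, $K$ is bounded below independently of $m$, so $\sigma$ is bounded. Let
\[
N_1^2=\sigma|v|^2+\frac\lambda{m\mu^2}|d|^2 ,
\]
so that $|v|\le N_1\le C|X|$. When we differentiate $N_1^2$ using \eqref{e:ode}, the products of $d$ with $v$ cancel. The product $v_1v_2$ has coefficient $2\sigma m\varpi(\sigma-\sigma^{-1})=4\sigma m\varpi/\sinh2K$. Hence
\[
|\dot N_1|\le\Bigl(\frac{|m\varpi|}{\sinh2K}+\frac C{1+t}\Bigr)N_1
\le\Bigl(\delta+\frac C{1+t}\Bigr)N_1 ,
\]
where we used that $|m\varpi|/\sinh2K\le C$ on $[0,t_0]$. This bounds $v$. The bound for $d$, with the prefactor, follows by integrating $|\frac d{dt}|d||\le CK|v|+C|d|/(1+t)$.

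On $[t_m,\infty)$ we have $K\le K_1$, so \eqref{e:slow} applies. Let
\[
N_2^2=(Q+\delta)v_1^2+(|P|+\delta)v_2^2+\delta_1^2|d|^2 .
\]
The principal part of $\frac d{dt}N_2^2$ is $2\bigl[(Q+\delta)P+(|P|+\delta)Q\bigr]v_1v_2$. If $P\ge0$, then by \eqref{e:P+Q} its size is at most
\[
2\sqrt{(P+\delta)(Q+\delta)}\,N_2^2\le2(\gamma+\sqrt{2\delta})N_2^2 .
\]
If $P<0$ it equals $2\delta(P+Q)v_1v_2$. This is at most $C\sqrt\delta\,N_2^2$ in size, because $Q\ge Q(K_*)$. The coupling term $C\delta_1^2|d||v|$ is at most $\delta N_2^2$ if $\delta_1$ is small, depending on $\delta$. All other terms are at most $C_\delta N_2^2/(1+t)$, since $P$ and $Q$ are Lipschitz. So
\[
|\dot N_2|\le\Bigl(\gamma+C\sqrt\delta+\frac{C_\delta}{1+t}\Bigr)N_2 ,
\]
and the bound follows without the prefactor.
\end{proof}

\subsection{An envelope for the growth}
The next lemma is proved in appendix~\ref{a:gamma}.

\begin{lemma}\label{l:gamma}
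\textup{(i)} For all $K>0$ we have $\gamma(K)<0.317$ and $\gamma(K)^2\le0.155K$. Also $\gamma(K)=0$ for $K\ge1.21$.

\textup{(ii)} We have $\gamma(0.3/\tau^2)>0.235$ for $0.55\le\tau\le0.8$, and $\gamma(0.3/\tau^2)>0.1648$ for $0.8\le\tau\le1$.
\end{lemma}

Given a large time $T$, let $R$ be the continuous function on $[0,T]$ with $R(T)=0$ and
\[
-\dot R=\begin{cases}0&\text{on }(0,\,0.55T),\\ 0.23&\text{on }(0.55T,\,0.8T),\\ 0.16&\text{on }(0.8T,\,T).\end{cases}
\]
Then $R(0)=0.0895T$ and $R(t)\ge0.0895(T-t)$. Our perturbation will be bounded by a multiple of $e^{-R(t)}$. The following inequality says that an error quadratic in the perturbation stays below this envelope, whichever mode carries it.

\begin{lemma}\label{l:key}
For all $m\ge1$ and $0\le s\le t\le T$,
\[
\Gamma_m(s,t)+R(t)-2R(s)\le C-0.0015\,(T-s).
\]
\end{lemma}
\begin{proof}
We first claim that $\Gamma_m(0,t)\le0.16t+C$. Fix $t_0'\ge t_0$ so that $t^2\mu(t)\le1.002^2s^2\mu(s)$ for $t\ge s\ge t_0'$. Let $s_m$ be the first time $t\ge t_0'$ at which $m\mu\le1.21$. Then $\Gamma_m(0,s_m)\le C$. For $t\ge s_m$, Lemma~\ref{l:gamma}(i) gives
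\[
\gamma(m\mu(t))\le1.002\sqrt{0.155\cdot1.21}\;\frac{s_m}t\le0.434\,\frac{s_m}t .
\]
So $\Gamma_m(s_m,t)\le0.434\,s_m\log(t/s_m)\le0.434\,t/e\le0.16t$, which proves the claim.

Suppose $s\le0.55T$, so that $R(s)=R(0)$. The function $0.16t+R(t)$ is largest at $t=0.55T$. So the left side of the inequality is at most $C+0.088T-R(0)=C-0.0015T$.

Suppose instead $s\ge0.55T$. Then $R(s)-R(t)\ge0.16(t-s)$ and $R(s)\ge0.16(T-s)$. So the left side is at most $0.157(t-s)-0.16(T-s)\le-0.003(T-s)$.
\end{proof}

\subsection{A growing mode}
From now on
\begin{equation}\label{e:n}
\eps=\mu(T),\qquad n=\lfloor0.3/\eps\rfloor .
\end{equation}
Thus $\eps$ is comparable to $T^{-2}$, and $n$ to $T^2$.

\begin{proposition}\label{p:grow}
For large $T$, system \eqref{e:ode} with $m=n$ has a solution such that
\[
|X(t)|\le Ce^{-R(t)-0.001(T-t)}\quad\text{for }0\le t\le T,\qquad v_2(T)\ge1/C .
\]
\end{proposition}
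\begin{proof}
As $T\to\infty$ we have $K(\tau T)\to0.3/\tau^2$, uniformly for $\tau$ in compact subsets of $(0,1]$. Let $\tau_*=\sqrt{0.3/K_*}$, which is less than $0.55$. Fix $\tau_1\in(\tau_*,0.55)$ with $0.317(\tau_1-\tau_*)<0.0002$. Since $K>K_*$ until a time $(\tau_*+o(1))T$, for large $T$ we have
\begin{equation}\label{e:early}
\Gamma_n(0,\tau_1T)\le0.0002T .
\end{equation}

On $[\tau_1T,T]$ the value of $K$ stays in a compact subset of $(0,K_*)$, so $\gamma\ge\gamma_1$ for some $\gamma_1>0$. Put $v_\pm=\sqrt Q\,v_1\pm\sqrt P\,v_2$. By \eqref{e:slow},
\[
\dot v_\pm=\pm\gamma v_\pm+O(|X|/T),\qquad
\frac d{dt}|d|\le C_1(|v_+|+|v_-|)+O(|X|/T).
\]
Consider the cone where $|v_-|\le\frac12v_+$ and $|d|\le(2C_1/\gamma_1)v_+$. For large $T$ it is forward invariant, because each of the ratios $|v_-|/v_+$ and $|d|/v_+$ is strictly decreasing when it reaches its upper limit. Take a nonzero solution that lies in the cone at time $\tau_1T$, normalized by $v_+(T)=1$. In the cone, $|X|$ and $v_2$ are both comparable to $v_+$, and $\dot v_+\ge(\gamma-C/T)v_+$. Hence $v_2(T)\ge1/C$ and
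\[
|X(t)|\le Ce^{-\Gamma_n(t,T)}\qquad\text{for }\tau_1T\le t\le T .
\]

By Lemma~\ref{l:gamma}(ii), $\gamma(K)\ge-\dot R+0.004$ on $[0.55T,T]$ for large $T$. This gives the required bound on that interval. It also gives $|X(t)|\le Ce^{-R(0)-0.0018T}$ on $[\tau_1T,0.55T]$. For $t\le\tau_1T$, apply Proposition~\ref{p:upper} backward from $\tau_1T$ with $\delta=0.0002$. By \eqref{e:early} this costs a factor at most $C(1+n)e^{0.0004T}\le Ce^{0.0008T}$, which finishes the proof.
\end{proof}

\section{Construction of nonlinear solutions}\label{s:nonlinear}

\subsection{Scaling and function spaces}
We rescale the unknowns and the boundary coordinate by
\[
f=\eps^2g,\qquad \phi=\eps^3\varphi,\qquad \theta=\eps x,
\]
so that $\D_x=\eps\D_\theta$. For $0\le t\le T$ put
\[
\Lambda(t)=1+T-t,\qquad L(t)=\frac{\mu(t)}\eps,\qquad r(t)=\frac\eps4\Bigl(2-\frac1{\Lambda(t)}\Bigr).
\]
Since $(1+T)/(1+t)\le\Lambda(t)$, for large $T$ we have
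\begin{equation}\label{e:L}
1\le L\le C\Lambda^2,\qquad \frac\eps4\le r\le\frac\eps2,\qquad \dot r=-\frac\eps{4\Lambda^2}.
\end{equation}

We shall use an auxiliary variable $y\in[-1,1]$. For $j=0,1$, let $\cA_j$ be the space of functions $G=\sum_{m\in\mathbb Z}\hat G_m(t,y)e^{im\theta}$ with continuous coefficients and finite norm
\[
\|G\|_j=\sum_m(1+\eps|m|)^j\sup_{t\in[0,T],\,|y|\le1}e^{r(t)|m|}\,|\hat G_m(t,y)| .
\]
These are Banach algebras, closed under complex conjugation, and $\D_x$ maps $\cA_1$ to $\cA_0$ with norm at most one. For real $\varphi$ independent of $y$, let $\varphi^c_m$ and $\varphi^s_m$ be the coefficients of $\cos m\theta$ and $\sin m\theta$, and set
\[
[\varphi]=\|\D_x\varphi\|_0+\|\varphi_{\rm odd}\|_0 ,
\]
where $\varphi_{\rm odd}$ is the part that is odd in $\theta$.

Our unknown is a pair $F=(g,\varphi)$ of real functions of $(\theta,t)$ with zero mean in $\theta$. Let $\cX_j$ be the Banach space of such pairs with norm
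\[
\|F\|_{\cX_j}=\sum_{m\ge1}(1+\eps m)^j\sup_te^{r(t)m}|F_m(t)|,\qquad
F_m=\Bigl(g^c_m,\ g^s_m,\ \frac{\eps m}{1+\eps m}\varphi^c_m,\ \varphi^s_m\Bigr).
\]
Clearly
\begin{equation}\label{e:norms}
\|g\|_1+[\varphi]\le C\|F\|_{\cX_1},\qquad
\|F\|_{\cX_0}\le C\|g\|_0+C\min\bigl(\|\varphi\|_0,[\varphi]\bigr).
\end{equation}
For $k>0$ we have $\frac1{2L}\le\frac k{1+k}\coth(Lk)\le1$. So $F_m$ compares with the vector $X$ in \eqref{e:mode} according to
\begin{equation}\label{e:compare}
\tfrac12L^2|X|\le|F_m|\le L^3|X| .
\end{equation}

\begin{definition}
A map between two of these spaces, defined near $0$, is a \emph{uniform series} if it equals $\sum_{j\ge0}N_j(F,\dots,F)$, where each $N_j$ is real $j$-linear with norm at most $C^{j+1}$, and where a continuous real function of $t$ that multiplies any one argument of $N_j$ can be pulled outside.
\end{definition}

Recall that $C$ is independent of $T$. Sums and products of uniform series are uniform series. So are compositions, when the inner series vanishes at $0$. Since $L\ge1$, a uniform series in $F$ is also one in $LF$.

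\subsection{Uniform estimates for the nonlinear terms}
Put $\zeta_0=\mu+i\theta$. The degeneration of the ellipse near its tips enters through the function
\[
\kappa=\eps\coth\zeta_0=\eps\Bigl(1+2\sum_{j\ge1}e^{-2j\zeta_0}\Bigr).
\]
Since $\mu-r\ge\eps/2$, we have $\|\kappa\|_1\le\eps\bigl(1+2\sum_{j\ge1}(1+2j\eps)e^{-j\eps}\bigr)\le C$. Define
\[
V=\D_x(\varphi+i\eps^{-3}\psi),\qquad W=\frac V{i+\varrho^{-2}\kappa g_x}.
\]
From \eqref{e:curve} we have $z_\theta=\varrho\,c\sinh\zeta_0\,(i+\varrho^{-2}\kappa g_x)$, and $H_zz_\theta=\eps^2V$. Also \eqref{e:ell} gives $|c\sinh\zeta_0|^{-2}=\re\coth\zeta_0$. So on the boundary
\begin{equation}\label{e:ZW}
Z=\eps\kappa W,\qquad |H_z|^2=\eps^3\varrho^{-2}(\re\kappa)\,|W|^2 .
\end{equation}
Write $\eps^{-3}\psi=\cH\varphi+\psi_1$. Then \eqref{e:sys} becomes
\begin{equation}\label{e:scaled}
\Bigl(D_tg-\D_x\cH\varphi,\ \ D_t\varphi+\cH\varphi+\frac\lambda\eps g\Bigr)=\cN(F),
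\end{equation}
where, after the mean of the second component is removed,
\[
\cN(F)=\Bigl(\D_x\psi_1,\ \ -\psi_1+\varrho^{-2}\bigl(\im V\,\re(\kappa W)-\tfrac12(\re\kappa)|W|^2\bigr)\Bigr).
\]

\begin{proposition}\label{p:nonlin}
For $LF$ in a ball about $0$ in $\cX_1$, with radius independent of $T$, the quantities $W\in\cA_0$ and $\cN(F)\in\cX_0$ are uniform series in $LF$. The series for $\cN$ starts at degree two. The series for $W$ starts with the linear term $\D_x(\cH\varphi-i\varphi)$.
\end{proposition}
\begin{proof}
\emph{1. Flattening the domain.} On the boundary $z=c\cosh\zeta$, where $\cosh\zeta=\varrho\cosh\zeta_0$. Hence $\sinh^2\zeta=(1+2f\coth^2\zeta_0)\sinh^2\zeta_0$. Integrating $d\zeta/df=\cosh\zeta_0/(\varrho\sinh\zeta)$ from $f=0$, we find
\[
\zeta=\zeta_0+\eps h,\qquad h=\kappa\int_0^g\frac{ds}{\sqrt{(1+2\eps^2s)(1+2\kappa^2s)}} .
\]
So $h\in\cA_1$ is a uniform series in $g$ that vanishes at $0$. Set
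\[
\tilde h(y,\theta)=\frac{1+y}2\,h(\theta)-\frac{1-y}2\,h(-\theta),\qquad \chi=\mu y+i\theta+\eps\tilde h .
\]
For functions on the strip, \emph{even} and \emph{odd} will refer to the map $(y,\theta)\mapsto(-y,-\theta)$. The map $\chi$ is odd. In the coordinates $(\mu y,\theta)$ it is a small Lipschitz perturbation of the identity. So it maps the strip $|y|\le1$ diffeomorphically onto the region between the curves $\pm(\zeta_0+\eps h)$. Modulo $\zeta\sim-\zeta$ and $\zeta\sim\zeta+2\pi i$, the map $c\cosh\zeta$ identifies this region with $\overline{\Omega_t}$.

A $C^1$ function $G(y,\theta)$ is a holomorphic function of $\chi$ exactly when $G_y\chi_\theta=G_\theta\chi_y$, that is,
\begin{equation}\label{e:belt}
G_y+iLG_x=b\,G_x,\qquad b=\frac{\tilde h_y+iL\tilde h_x}{i+\tilde h_x}.
\end{equation}
Here $b\in\cA_0$ is even, and is a uniform series in $LF$ that vanishes at $0$. Suppose $G$ is an even periodic solution with $\re G=\varphi$ at $y=1$. Then it descends to a holomorphic function on $\Omega_t$, the singularities at the foci being removable. By uniqueness for the Dirichlet problem, $\eps^3G=H(c\cosh\chi)$ up to an imaginary constant. So it suffices to construct such a $G$.

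\emph{2. The problem with $b=0$.} It is solved by
\[
\cE\varphi=\hat\varphi_0+\sum_{m\ge1}\Bigl(\frac{\varphi^c_m}{\cosh m\mu}-\frac{i\varphi^s_m}{\sinh m\mu}\Bigr)\cosh m(\mu y+i\theta),
\]
whose value at $y=1$ is $\varphi+i\cH\varphi$. Since $\eps m\coth(m\mu)\le1+\eps m$, we have
\begin{equation}\label{e:E}
\|\D_x\cE\varphi\|_0\le C[\varphi],\qquad [\cH\varphi]\le C\|\varphi\|_1 .
\end{equation}
For odd $q\in\cA_0$ define $\cS q$ by
\[
\widehat{(\cS q)}_m(y)=\int_{\operatorname{sgn}m}^ye^{m\mu(y-y')}\,\hat q_m(y')\,dy' ,
\]
with $\operatorname{sgn}0=0$. Then $\cS q$ is even and $(\D_y+iL\D_x)\cS q=q$. The exponent is never positive, and the integral of the kernel is at most $\min(2,1/(\eps|m|))$ in size. So $\|\cS q\|_1\le C\|q\|_0$. Put
\[
\cT q=\cS q-\cE\bigl(\re\cS q|_{y=1}\bigr).
\]
This is even, solves the same equation, and has zero real part at $y=1$. By \eqref{e:E},
\begin{equation}\label{e:T}
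\|\D_x\cT q\|_0+\bigl[\im\cT q|_{y=1}\bigr]\le C\|q\|_0 .
\end{equation}

\emph{3. Conclusion.} The function $G=\cE\varphi+\cT q$ solves \eqref{e:belt} if $q=b\,\D_x\cE\varphi+b\,\D_x\cT q$. When $\|b\|_0$ is small, this equation has the odd solution
\[
q=\sum_{j\ge0}(b\,\D_x\cT)^j\bigl(b\,\D_x\cE\varphi\bigr).
\]
By \eqref{e:norms}, \eqref{e:E} and \eqref{e:T}, $q\in\cA_0$ is a uniform series in $LF$ that starts at degree two. Now $\psi_1=\im\cT q|_{y=1}$ up to a function of $t$, and $V=\D_x(\varphi+i\cH\varphi+i\psi_1)$. The claim about $W$ follows, since $\cA_0$ is an algebra and $\|\kappa\|_1\le C$. For $\cN$, use the second inequality in \eqref{e:norms}. We estimate $\psi_1$ in the seminorm $[\,\cdot\,]$ by \eqref{e:T}, and the other terms in $\cA_0$.
\end{proof}

\subsection{The fixed point}
Set
\[
\eta=\sqrt\eps,\qquad w(t)=\eta e^{-R(t)} .
\]
Let $F^{\rm lin}$ be $\eta$ times the solution of \eqref{e:lin} given by Proposition~\ref{p:grow}, written in the variables $(g,\varphi)$.

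\begin{proposition}\label{p:exist}
For large $T$, equation \eqref{e:scaled} has a smooth solution $F$ on $[0,T]$ such that $F(0)=F^{\rm lin}(0)$ and
\[
\|F/w\|_{\cX_1}\le C,\qquad \|(F-F^{\rm lin})/w\|_{\cX_1}\le C\eta .
\]
\end{proposition}
\begin{proof}
Write $F=wY$ and $F^{\rm lin}=wY^{\rm lin}$. Since $\eps n\le0.3$, Proposition~\ref{p:grow} with \eqref{e:L} and \eqref{e:compare} gives $\|Y^{\rm lin}\|_{\cX_1}\le C$. Also $wL\le C\eta$ on $[0,T]$. Let $\cN_j$ be the terms of the series for $\cN$ in Proposition~\ref{p:nonlin}. Then
\[
\mathcal Q(Y):=(wL)^{-2}\cN(wY)=\sum_{j\ge2}(wL)^{j-2}\cN_j(Y,\dots,Y).
\]
So on any fixed ball in $\cX_1$, the map $\mathcal Q$ into $\cX_0$ is bounded and Lipschitz, uniformly for large $T$.

Let $\Pi_m(t,s)$ be the propagator of the linear equation, acting on the vector $F_m$. By Duhamel's formula we must solve $Y=Y^{\rm lin}+\mathcal D\mathcal Q(Y)$, where
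\[
(\mathcal DJ)_m(t)=\frac1{w(t)}\int_0^t\Pi_m(t,s)\,(wL)^2(s)\,J_m(s)\,ds .
\]
We claim that
\begin{equation}\label{e:duh}
\|\mathcal DJ\|_{\cX_1}\le C\eta\,\|J\|_{\cX_0}.
\end{equation}
For $s\le t$ put $\Delta=m(r(s)-r(t))\ge0$. By \eqref{e:L} we have $\mu\le C\Lambda^4|\dot r|$, so $m\int_s^t\mu\le C\Lambda(s)^4\Delta$. Proposition~\ref{p:upper} with $\delta=0.0005$, together with \eqref{e:compare}, yields
\[
e^{r(t)m}\,|\Pi_m(t,s)|\,e^{-r(s)m}\le C\Lambda(s)^{10}\,(1+\Delta)e^{-\Delta}\,e^{\Gamma_m(s,t)+0.0005(t-s)} .
\]
Multiply by $(wL)^2(s)/w(t)\le C\eta\Lambda(s)^4e^{R(t)-2R(s)}$ and apply Lemma~\ref{l:key}. The product is at most
\[
C\eta\,\Lambda(s)^{14}e^{-0.001(T-s)}e^{-\Delta/2}\le C\eta\,\Lambda(s)^{-2}e^{-\Delta/2}.
\]
Since $\eps m\Lambda(s)^{-2}=-4\,\D_s\Delta$ and $\int_0^T\Lambda^{-2}\le1$, we have
\[
(1+\eps m)\int_0^t\Lambda(s)^{-2}e^{-\Delta/2}\,ds\le9 .
\]
Taking the supremum in $t$ and summing over $m$ proves \eqref{e:duh}.

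For large $T$, the map $Y\mapsto Y^{\rm lin}+\mathcal D\mathcal Q(Y)$ is therefore a contraction of the unit ball about $Y^{\rm lin}$. Its fixed point obeys the stated bounds.

Since $r\ge\eps/4$, the functions $f$ and $\phi$ are analytic in $\theta$. By the equation they are $C^1$ in time with values in every $C^k$. The solution of the Dirichlet problem depends smoothly on the domain and the data in H\"older spaces. So repeated use of \eqref{e:sys} shows that $f$ and $\phi$ are smooth in time.
\end{proof}

\section{Loss of the Taylor sign condition}\label{s:sign}

\subsection{Proof of Theorem~\ref{t:quant}}
Take the solution of \eqref{e:euler} given by Propositions~\ref{p:exist} and~\ref{p:red}. Part (a) follows from Proposition~\ref{p:grow} and \eqref{e:n}, because $R(0)=0.0895T$. By Propositions~\ref{p:nonlin} and~\ref{p:exist} we have, uniformly in $\theta$ and $t$,
\begin{equation}\label{e:W}
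|g|+|W|\le C\eta,\qquad W=\D_x(\cH\varphi^{\rm lin}-i\varphi^{\rm lin})+O(\eta^2).
\end{equation}
Hence $|f|\le C\eps^{5/2}$. By \eqref{e:ZW} and the maximum principle, $|\nabla\Phi|\le C\eps^2$. This proves (b).

Suppose that (c) fails. Then $a\ge0$ throughout $[T-1,T]$ for a sequence of values $T\to\infty$. Write $t=T+s$ with $-1\le s\le0$, and put $k=0.3$. On this interval $L\to1$ and $n\mu\to k$ uniformly. By \eqref{e:slow} and Proposition~\ref{p:grow}, along a subsequence $v(T+s)$ converges uniformly to a solution $\bar v(s)$ of
\[
\bar v_1'=P(k)\bar v_2,\qquad \bar v_2'=Q(k)\bar v_1,\qquad \bar v_2(0)>0 .
\]
Consequently $\varphi^{\rm lin}/\eta$ and $\cH\varphi^{\rm lin}/\eta$ converge, with their $x$-derivatives and locally uniformly in $(s,x)$, to
\[
\bar\varphi=\bar v_1\coth k\,\cos kx+\bar v_2\sin kx,\qquad
\bar\psi=\bar v_1\sin kx-\bar v_2\coth k\,\cos kx .
\]
Also $\kappa=\eps\coth(\eps L+i\eps x)\to(1+ix)^{-1}$. So by \eqref{e:ZW} and \eqref{e:W},
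\begin{equation}\label{e:Zlim}
\frac Z{\eps\eta}\ \longrightarrow\ \mathcal Z(s,x)=\frac{(\bar\psi_x-x\bar\varphi_x)-i(\bar\varphi_x+x\bar\psi_x)}{1+x^2}
\end{equation}
locally uniformly.

Follow the boundary particle that is at the tip $\theta=0$ at time $T$. By \eqref{e:a} its coordinate satisfies $\dot x=\varpi/\eps+O(\eta)\to1$, so $x(T+s)\to s$. Integrate the first formula in \eqref{e:a} from $T+s$ to $T$ and divide by $\eps\eta$. The terms $\lambda\varrho^2=O(\eps^2)$ and $|H_z|^2=O(\eps^4)$ disappear in the limit, since $\eps\eta=\eps^{3/2}$. As $(\nu\cdot z)a\ge0$, we obtain
\begin{equation}\label{e:contra}
\int_s^0\mathfrak a(s')\,ds'\ge0\quad\text{for }-1\le s\le0,\qquad\text{where}\quad
\mathfrak a(s)=\frac d{ds}\re\mathcal Z(s,s)+\im\mathcal Z(s,s).
\end{equation}

On the other hand, \eqref{e:Zlim} shows that $\mathfrak a(0)$ is the value of $\bar\psi_{xs}+\bar\psi_{xx}-2\bar\varphi_x$ at $s=x=0$. At that point
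\[
\bar\psi_{xs}=kP(k)\bar v_2,\qquad \bar\psi_{xx}=k\bigl(Q(k)+1\bigr)\bar v_2,\qquad \bar\varphi_x=k\bar v_2 .
\]
Therefore, by \eqref{e:P+Q},
\[
\mathfrak a(0)=k\,\bar v_2(0)\Bigl(\frac{2k}{\sinh2k}-1\Bigr)<0 .
\]
Since $\mathfrak a$ is continuous, this contradicts \eqref{e:contra} for $s$ near $0$. This proves (c). \qed

\subsection{Proofs of Theorem~\ref{t:main} and Corollary~\ref{c:life}}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Lemma~\ref{l:dense} there are generic motions $A^j$ whose initial data converge to those of $A$. Fix $j$ and apply Theorem~\ref{t:quant} to $A^j$. By part (a), the initial values of $f$ and $\phi$ tend to zero in every $C^k$ as $T\to\infty$. Parametrize the initial domain by
\[
\Xi(\xi)=\bigl(1+\chi_0(|\xi|)(\varrho-1)\bigr)A^j(0)\xi ,
\]
where $\varrho$ is evaluated at $\vartheta=\arg\xi$, and $\chi_0$ is a smooth cutoff that vanishes near $0$ and equals $1$ near $1$. Then $\Xi\to A^j(0)$ in every $C^k(\overline B)$, and Schauder estimates give $\nabla\Phi\circ\Xi\to0$ in every $C^k(\overline B)$. Choosing $T=T_j$ large enough, we obtain data that converge in $C^\infty$ to those of $A$.

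The initial pressure solves $-\Delta p=\tr\bigl((\nabla u)^2\bigr)$ with $p=0$ on the boundary. So the initial Taylor coefficients converge uniformly to that of $A$, which is positive. After discarding finitely many $j$ we have (i). Part (ii) is Theorem~\ref{t:quant}(c).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:life}]
Consider one of the smooth solutions in Theorem~\ref{t:main}, and let $T_*\in(0,T_j)$ be the first time at which $\min a=0$. On $[0,T_*)$ this solution is continuous with values in $\mathbf H^s$. By uniqueness it agrees there with the maximal solution in $\mathbf H^s$. Its state at time $T_*$ does not belong to $\mathbf H^s$. So the lifespan is $T_*$.
\end{proof}

\appendix

\section{Elementary bounds for the growth rate}\label{a:gamma}

\begin{proof}[Proof of Lemma~\ref{l:gamma}]
From \eqref{e:PQ} we have $PQ=2K\coth2K-1-K^2$. Lambert's continued fraction
\[
x\coth x=1+\cfrac{x^2}{3+\cfrac{x^2}{5+\cfrac{x^2}{7+\cdots}}}
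\]
has positive terms. Stopping at $5$ therefore gives a lower bound, and stopping at $7$ an upper bound. With $x=2K$ and $y=K^2$, these bounds read
\begin{equation}\label{e:pade}
\frac{y(5-4y)}{15+4y}\le PQ\le\frac{y(35-24y)}{105+40y}.
\end{equation}

The right side is less than $0.1$, because $24y^2-31y+10.5$ has negative discriminant. So $\gamma<0.317$. The right side is negative for $K\ge1.21$, so $\gamma=0$ there. Finally, the maximum of $K(35-24K^2)/105$ over $K>0$ is $\frac29\sqrt{35/72}<0.155$, so $\gamma^2\le0.155K$. This proves (i).

The left side of \eqref{e:pade} equals $5-y-75/(15+4y)$, which is concave in $y$. On an interval it is thus bounded below by its values at the endpoints. For $K=0.3/\tau^2$ with $\tau=0.55$, $0.8$ and $1$, these values exceed $0.0553$, $0.0570$ and $0.02718$ respectively. Since $0.235^2<0.0553$ and $0.1648^2<0.02718$, this proves (ii).
\end{proof}

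\end{document}
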